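\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\OO}{\mathcal O}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\ol}{\overline}

\title{Rigidity of Teichm\"uller space among quasi-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\T$ be a Teichm\"uller space of dimension $k\ge2$. Suppose that a finite index subgroup of the mapping class group acts properly discontinuously on a rationally acyclic complex manifold, and that the quotient is, up to a finite cover, Zariski open in a compact K\"ahler manifold. We show that the manifold has a unique equivariant holomorphic or conjugate holomorphic map to $\T$. Every fiber of this map is irreducible and has the compactly supported rational cohomology of an affine space. In dimension $k$ the map is an isomorphism. This frees the holomorphic rigidity theorem of Daskalopoulos and Mese from its codimension and algebraicity hypotheses, weakens contractibility to rational acyclicity, and describes what happens in every other dimension.
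\end{abstract}
\maketitle

\section{Introduction}

\subsection{Results and earlier work}
Throughout, $S$ is an oriented surface of genus $g$ with $p$ punctures, where $k=3g-3+p\ge2$. Its Teichm\"uller space is $\T$ and its mapping class group is $\Mod$. A connected complex manifold is \emph{quasi-K\"ahler} if it is the complement of a closed analytic subset in a compact K\"ahler manifold. We abbreviate ``holomorphic or conjugate holomorphic'' to \emph{$\pm$holomorphic}.

\begin{theorem}[{\bf Holomorphic rigidity}]\label{main}
Let a finite index subgroup $\Gamma$ of $\Mod$ act properly discontinuously by biholomorphisms on a connected complex manifold $\tilde M$. Assume that
\begin{itemize}
\item[(i)] $H_i(\tilde M;\Q)=0$ for all $i>0$;
\item[(ii)] some finite index subgroup of $\Gamma$ acts freely with quasi-K\"ahler quotient.
\end{itemize}
Then there is a unique $\Gamma$-equivariant $\pm$holomorphic map $u:\tilde M\to\T$. It is surjective, and every fiber $F$ is irreducible of dimension $r=\dim_\C\tilde M-k$ with
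\[
H^*_c(F;\Q)\cong H^*_c(\C^r;\Q).
\]
In particular $\dim_\C\tilde M\ge k$, and if equality holds then $u$ is $\pm$biholomorphic.
\end{theorem}

\begin{corollary}\label{cor}
{\rm (a)} Let $\Gamma\subset\Mod$ be torsion-free of finite index, and let $M$ be quasi-K\"ahler of dimension at most $k$. Every homotopy equivalence $M\to\T/\Gamma$ is homotopic to a $\pm$biholomorphism.

{\rm (b)} If bounded holomorphic functions separate the points of $\tilde M$ in Theorem~\ref{main}, for instance if $\tilde M$ is a bounded domain of any dimension, then $u$ is $\pm$biholomorphic.
\end{corollary}

Theorem~\ref{main} combines two independent results. The first produces the map. A homomorphism $\rho:\pi_1(M)\to\Mod$ is \emph{sufficiently large} if its image contains two independent pseudo-Anosov elements \cite{MP}. It \emph{factors through a curve} if $\rho=\rho_C\circ q_*$, where $q:M\to C$ is a holomorphic map to a smooth quasiprojective curve, $q_*$ is surjective on $\pi_1$, and $\rho_C$ is a homomorphism. It \emph{virtually} factors through a curve if this holds on a finite cover of $M$.

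\begin{theorem}[{\bf Existence}]\label{exist}
Let $M$ be quasi-K\"ahler, let $\rho:\pi_1(M)\to\Mod$ be sufficiently large, and let $\tilde M$ be the cover of $M$ with group $\ker\rho$. There is at most one $\rho$-equivariant $\pm$holomorphic map $\tilde M\to\T$. If $\rho$ does not virtually factor through a curve, there is exactly one.
\end{theorem}

The second controls the fibers. Let $\mathcal M_h[3]$ be the moduli space of genus $h$ curves with level $3$ structure.

\begin{theorem}[{\bf Acyclicity}]\label{acyclic}
Let $N$ be a smooth connected quasiprojective variety that has a morphism with finite fibers to $\mathcal M_h[3]$ for some $h\ge2$. Let $M$ be quasi-K\"ahler and $f:M\to N$ holomorphic. Assume that $H^*(N;L)\to H^*(M;f^*L)$ is bijective for every local system $L$ of finite dimensional $\Q$-vector spaces. Then $\Q_N\to Rf_*\Q_M$ is an isomorphism. Every fiber $F$ of $f$ is nonempty and irreducible of dimension $r=\dim M-\dim N$, and $H_c^*(F;\Q)\cong H_c^*(\C^r;\Q)$.
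\end{theorem}

The model for these statements is Siu's strong rigidity theorem for compact K\"ahler manifolds \cite{Siu}. Jost and Yau \cite{JY} took up the case of Teichm\"uller space. Daskalopoulos and Mese \cite{DM1} developed the necessary regularity theory for harmonic maps into the Weil-Petersson completion, which Sun \cite{Sun} has since sharpened.

The rigidity theorem \cite[Theorem 1.1]{DM1} asserts that $\tilde M$ is equivariantly $\pm$biholomorphic to $\T$ under the following hypotheses: $S$ is closed, $\Gamma=\Mod$, $\tilde M$ is contractible and K\"ahler, and a finite cover $M$ of the quotient is quasiprojective and has an algebraic compactification with boundary of codimension at least $3$. In \cite{DM2} the same authors construct pluriharmonic maps of possibly infinite energy on quasiprojective varieties. They announce there, for a sequel, a version of the rigidity theorem that allows punctures and omits the codimension condition. We do not know of a published proof.

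Theorem~\ref{main} proves the announced statement in dimension $k$, the only dimension in which its conclusion can hold (see Remark~\ref{sharp}). It goes further in four respects. The quotient need not be algebraic, $\tilde M$ need only be rationally acyclic, only a finite index subgroup needs to act, and all dimensions are treated. For quasiprojective $M$, Theorem~\ref{exist} is close to \cite[Theorem 5]{DM2}, but our proof is different and does not use that paper.

Theorem~\ref{acyclic} is related to a question of Bobadilla and Koll\'ar \cite{BK}. The nearest results we know are those of Koll\'ar-Pardon \cite{KP} and Liu-Maxim-Wang \cite{LMW}, which concern morphisms of projective varieties. Here $N$ need not be compact and $f$ need not be proper.

From \cite{DM1} we use only the theorem on finite energy maps, recalled as Theorem~\ref{DM} below. The deduction of rigidity from it in \cite[Section 8]{DM1} obtains the rank of the harmonic map from a nonzero class in $H_{6g-7}$ of a finite cover of moduli space. Since the virtual cohomological dimension is $4g-5$ \cite{Harer}, there is no such class, and we rely on neither that argument nor its conclusion.

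\begin{remark}\label{sharp}
(1) The manifolds $\T\times\C^r$ satisfy the hypotheses of Theorem~\ref{main}, so every $r\ge0$ occurs. They also satisfy those of the statement announced in \cite{DM2}, which must therefore be read with the hypothesis $\dim\tilde M=k$. We read \cite[Theorem 1.1]{DM1} in the same way, and do not claim that its codimension condition determines the dimension. For a projective compactification, that condition passes from $M$ to the total space of $\OO(1)|_M$, compactified by the projective cone.

(2) Hypothesis (ii) cannot be omitted. For small $\epsilon$, the interior of the $\epsilon$-thick part of $\T$ is an invariant contractible domain \cite{JW}. It is not equivariantly $\pm$biholomorphic to $\T$, because by Theorem~\ref{main} the identity is the only equivariant $\pm$holomorphic self-map of $\T$.

(3) The theorem fails for $k=1$, since finite covers of the modular curve can be deformed.
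\end{remark}

\subsection{The main technical points}
There are two difficulties.

\medskip
{\sc First difficulty: finding a map of finite energy.}
If the monodromy around a boundary divisor has a pseudo-Anosov piece, there is no equivariant map of finite energy. We show that this happens only when $\rho$ virtually factors through a curve. The logarithms of the stretch factors define a boundary divisor with topologically trivial normal bundle. Residual finiteness of $\Mod$ gives three disjoint copies of it in a finite cover, and the Hodge index theorem then gives a fibration. In the remaining case a finite energy map exists, and \cite{DM1} supplies a pluriharmonic one. If its rank is $2$, its fibers have finite volume and again yield a fibration.

The first dichotomy is modeled on that of Corlette and Simpson \cite{CS} for rank two local systems; see also \cite{CLPT}. The use of three disjoint divisors comes from Totaro \cite{Totaro} and Pereira \cite{Pereira}. The analysis of maps of low rank follows the compact case \cite{Sampson,CT}.

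\medskip
{\sc Second difficulty: lack of properness.}
An algebraic homotopy equivalence between open varieties of the same dimension can be far from bijective, as polynomial self-maps of $\C^n$ show. We exploit the family of curves over $N$. The map $f$ remains a cohomology isomorphism after base change to any fiber power of this family. By Deligne's mixed Hodge theory, it then induces isomorphisms on the cohomology of logarithmic forms twisted by any tensor power of the Hodge bundle. The determinant of the Hodge bundle is ample on the Satake compactification, so Serre's theorems turn these global isomorphisms into local ones.

\subsection{Outline of the paper}
Section~\ref{s:prelim} collects background and proves a lemma on stabilizers of laminations. Section~\ref{s:curves} gives a criterion for factoring through a curve, and Section~\ref{s:infty} applies it to the monodromy at infinity. Theorem~\ref{exist} is proved in Section~\ref{s:exist}. Section~\ref{s:acyclic} reduces Theorem~\ref{acyclic} to a key lemma, whose proof occupies Section~\ref{s:key}. Theorem~\ref{main} and Corollary~\ref{cor} follow in Section~\ref{s:main}.

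\section{Compactifications, Teichm\"uller space and the mapping class group}\label{s:prelim}

\subsection{Quasi-K\"ahler manifolds}
Let $M$ be quasi-K\"ahler of dimension $n$. A \emph{good compactification} is a compact K\"ahler manifold $\ol M\supset M$ such that $D=\ol M\setminus M$ is a simple normal crossing divisor. A manifold that is projective over a compact K\"ahler manifold is K\"ahler. By resolution of singularities, good compactifications therefore exist, and subvarieties of $\ol M$ have K\"ahler resolutions. By the Grauert-Remmert theorem, a finite cover $M_1\to M$ extends to a normal branched cover of $\ol M$, the \emph{normalization of $\ol M$ in $M_1$}. Resolving it gives a good compactification of $M_1$.

Each point of $\ol M$ has arbitrarily small \emph{standard polydisc} neighborhoods $B$, for which $B\cap M\cong(\D^*)^s\times\D^{n-s}$. The group $\pi_1(B\cap M)$ is abelian and generated by meridians of components of $D$. The group $\pi_1(M)$ is finitely generated. Given a K\"ahler form $\omega_0$ on $\ol M$, the Poincar\'e type construction \cite{CG} gives a complete K\"ahler metric $\omega\ge\omega_0$ of finite volume on $M$.

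\subsection{The Weil-Petersson completion}
The Weil-Petersson metric is real analytic and K\"ahler. Its sectional curvature is negative, and its holomorphic sectional curvature is bounded above by a negative constant \cite{W1}. The completion $(\ol\T,d)$ is an NPC space. A geodesic segment with one endpoint in $\T$ lies in $\T$, except possibly for its other endpoint. Every multitwist has a fixed point in $\ol\T$, where we count the identity as a multitwist. For these facts see \cite{DW,W2,Yamada}.

We identify $\rho$-equivariant maps with sections of the flat bundle over $M$ defined by $\rho$. Their energy is computed on $M$.

\begin{theorem}[{\cite[Theorem 1.2 and Corollary 1.3]{DM1}}]\label{DM}
Let $M$ be a complete K\"ahler manifold of finite volume with finitely generated fundamental group, and let $\rho:\pi_1(M)\to\Mod$ be sufficiently large. If some $\rho$-equivariant map into $\T$ has finite energy, then there is a $\rho$-equivariant pluriharmonic map into $\T$ of finite energy. It is $\pm$holomorphic if its real rank is at least $3$ somewhere.
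\end{theorem}

The finiteness of the energy in the conclusion is part of the construction in \cite[Section 7]{DM1}.

\subsection{Stabilizers of laminations}
Let $\Mod_3$ be the kernel of the action of $\Mod$ on $H_1(S;\Z/3)$. We use the following standard facts \cite{Ivanov,MP}.

The group $\Mod_3$ is torsion-free. If one of its elements preserves a multicurve, then it preserves each curve, each side of each curve, and each complementary component. An element of $\Mod_3$ that is not a multitwist has a \emph{pseudo-Anosov piece}, that is, a component of the complement of its canonical reduction system on which it is pseudo-Anosov. The piece may be all of $S$. A pseudo-Anosov class acts on projective measured laminations with north-south dynamics, and generates a finite index subgroup of the stabilizer of either fixed point. Finally, $\Mod$ is residually finite \cite{Grossman}.

\begin{lemma}\label{group}
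Let $G\subset\Mod_3$ contain two independent pseudo-Anosov elements, and suppose that $\phi\in G$ is not a multitwist. There are a subgroup $H\subset G$ containing $\phi$ and a homomorphism $\chi:H\to\Z$ with $\chi(\phi)\ne0$ such that:
\begin{itemize}
\item[(a)] if $a\in H$ and $\chi(a)\ne0$, then $H$ contains the centralizer of $a$ in $G$;
\item[(b)] for each $a\in G$, only finitely many cosets $bH$ satisfy $b^{-1}ab\in H$ and $\chi(b^{-1}ab)\ne0$;
\item[(c)] $H$ is an intersection of finite index subgroups of $G$;
\item[(d)] no nontrivial subgroup of $H$ is normalized by a finite index subgroup of $G$. In particular $H$ has infinite index.
\end{itemize}
\end{lemma}

\begin{proof}
Let $R$ be a pseudo-Anosov piece of $\phi$ and $\mu$ its attracting measured lamination, regarded as a lamination on $S$. Let $H$ be the stabilizer in $G$ of the projective class $[\mu]$. Since $\mu$ fills $R$, each $a\in H$ preserves $R$. Viewing $R$ as a punctured surface, $a|_R$ lies in the stabilizer $\Sigma$ of $[\mu]$ in the mapping class group of $R$, and $\langle\phi|_R\rangle$ has finite index in $\Sigma$. Let $\chi(a)$ be the logarithm of the factor by which $a$ scales $\mu$. The image of $\chi$ is infinite cyclic, and we rescale it to $\Z$.

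If $\chi(a)\ne0$, then $R$ is a pseudo-Anosov piece of $a$ and $[\mu]$ is one of its two laminations. An element of $G$ commuting with $a$ preserves the canonical reduction system of $a$. It therefore preserves $R$ and both laminations. This gives (a). For $bH$ as in (b), the class $b[\mu]$ is one of the finitely many laminations of the pseudo-Anosov pieces of $a$. This gives (b).

For (c), choose $j>0$ such that $\phi^j|_R$ generates a normal subgroup of $\Sigma$. It is central, because conjugation preserves scaling factors. Each $a\in H$ is the product of a class $a_R$ supported in $R$ and a class supported outside $R$. Put $\tau=(\phi^j)_R$. The commutator $[a,\tau]=[a_R,\tau]$ is trivial on the punctured surface $R$, so it lies in the free abelian group $T$ generated by the twists about $\partial R$. Both $H$ and $\tau$ centralize $T$, so $a\mapsto[a,\tau]$ is a homomorphism $H\to T$. It vanishes on the finite index subgroup where $a|_R\in\langle\phi^j|_R\rangle$, since there $a_R\in\langle\tau\rangle T$. Hence it vanishes identically.

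Conversely, an element commuting with $\tau$ fixes $[\mu]$. So $H$ is the centralizer of $\tau$ in $G$. If $b\in G\setminus H$, take a finite quotient of $\Mod$ in which $[b,\tau]$ survives. The elements of $G$ that commute with $\tau$ in this quotient form a finite index subgroup containing $H$ but not $b$.

For (d), let $\Lambda\subset H$ be normalized by a finite index subgroup $G_1$. Then $\Lambda$ fixes $b[\mu]$ for all $b\in G_1$. If $b\in G_1$ is pseudo-Anosov, the sequence $b^j[\mu]$ converges to a fixed point of $b$, and $\Lambda$ fixes that point. Thus each element of $\Lambda$ has a positive power in $\langle b\rangle$. Applying this to two independent pseudo-Anosov elements of $G_1$ shows that $\Lambda$ is a torsion group, hence trivial.
\end{proof}

\section{Maps onto curves}\label{s:curves}

The divisors in the next lemma may meet one another at infinity. After a pigeonhole step that deals with this, the argument is the classical one of Castelnuovo-de Franchis and Jouanolou; compare \cite{Ghys}.

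\begin{lemma}\label{fibration}
Let $M$ be quasi-K\"ahler of dimension at least $2$, with good compactification $\ol M$, and let $\rho:\pi_1(M)\to G$ be a surjection onto a torsion-free group. Let $\{Z_t\}$ be an uncountable family of prime divisors of $\ol M$ whose intersections with $M$ are nonempty and pairwise disjoint. Then there is an index $t$ such that
\begin{itemize}
\item[(a)] $\Lambda=\rho(\pi_1(Z_t\cap M))$ is normal in $G$;
\item[(b)] if $\Lambda$ is trivial, then $\rho$ factors through a curve.
\end{itemize}
\end{lemma}

\begin{proof}
{\sc Step 1.} \emph{Some nonconstant meromorphic function is constant on infinitely many $Z_t$.}

Since $H^2(\ol M;\Z)$ is countable, we may assume that all $Z_t$ have the same class. Let $\nu_t:W_t\to Z_t$ be a K\"ahler resolution. For $s\ne t$, the effective divisor $\nu_t^*Z_s$ is supported in $\nu_t^{-1}(D)$, and its volume does not depend on $s$. So for fixed $t$ it takes finitely many values. After passing to an uncountable subfamily, the number of values is at most some $m$ independent of $t$.

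Fix $2m+1$ members of the family. For every other $t$, three of them have the same pullback to $W_t$. Hence there are three members, say $Z_0,Z_1,Z_2$, such that
\begin{equation}\label{same}
\nu_t^*Z_0=\nu_t^*Z_1=\nu_t^*Z_2
\end{equation}
for infinitely many $t$. We keep only these $t$.

Let $f_i$ denote a local equation of $Z_i$. For $i=1,2$, the $\partial\bar\partial$-lemma gives a real function $\psi_i$ on $\ol M\setminus(Z_0\cup Z_i)$ such that $\psi_i-\log|f_i/f_0|$ extends pluriharmonically near each point of $\ol M$. Then $\eta_i=\partial\psi_i$ is a closed meromorphic $1$-form with polar divisor $Z_0+Z_i$. By \eqref{same}, $\psi_i\circ\nu_t$ extends to a pluriharmonic function on $W_t$, so it is constant.

Thus $\eta_1$ and $\eta_2$ are both conormal to $Z_t$ at its general point. The meromorphic form $\eta_1\wedge\eta_2$ vanishes along infinitely many prime divisors, and so it is zero. Write $\eta_1=F\eta_2$. The meromorphic function $F$ is nonconstant because the polar divisors differ, and $dF\wedge\eta_2=0$. For all but finitely many $t$, the function $F$ is holomorphic and $\eta_2\ne0$ at a general point of $Z_t$. For these $t$, $F$ is constant on $Z_t$.

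{\sc Step 2.} \emph{Construction of $q$.}

Let $\beta:X\to\ol M$ be a smooth modification on which $F$ becomes a holomorphic map to $\mathbb P^1$. Let $q:X\to\ol C$ be the map with connected fibers in its Stein factorization. All but finitely many fibers of $q$ are smooth and irreducible, so infinitely many $Z_t$ are images of entire fibers.

For $x\in M$, the compact connected analytic set $\beta^{-1}(x)$ maps either to a point or onto $\ol C$. In the second case $x$ would lie on two of the $Z_t$, which is excluded. So $F$ has no indeterminacy in $M$, and we can take $X$ to be a good compactification of $M$. The set $C=q(M)$ is Zariski open in $\ol C$.

{\sc Step 3.} \emph{Fundamental groups.}

Over a nonempty Zariski open set $C_0\subset C$, the map $q$ is a submersion on $X$ and on every boundary stratum. Hence $M_0=M\cap q^{-1}(C_0)\to C_0$ is a fiber bundle with connected fibers. One of the fibers is some $Z_t\cap M$, and
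\[
\pi_1(Z_t\cap M)\to\pi_1(M_0)\to\pi_1(C_0)\to1
\]
is exact. Since $\pi_1(M_0)\to\pi_1(M)$ is onto, (a) follows, and $q_*:\pi_1(M)\to\pi_1(C)$ is onto.

If $\Lambda$ is trivial, $\rho$ induces $\rho_0:\pi_1(C_0)\to G$. Given $c\in C\setminus C_0$, choose a small holomorphic disc in $M$ that meets $q^{-1}(c)$ exactly at its center. Its boundary is null-homotopic in $M$ and maps to a positive power of a loop around $c$. As $G$ is torsion-free, $\rho_0$ kills that loop. So $\rho_0$ descends to $\pi_1(C)$, proving (b).
\end{proof}

\section{The monodromy at infinity}\label{s:infty}

\begin{proposition}\label{infty}
Let $M$ be quasi-K\"ahler with good compactification $\ol M$. Suppose that $\rho:\pi_1(M)\to\Mod$ is sufficiently large and does not virtually factor through a curve. Then the image of each meridian of $D$ has a positive power that is a multitwist.
\end{proposition}

\begin{proof}
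The hypothesis forces $n=\dim M\ge2$. Suppose that the conclusion fails. In a finite cover, some positive power of the offending meridian is again a meridian. So we may assume that the image $G$ of $\rho$ lies in $\Mod_3$, and that the image $\phi$ of some meridian is not a multitwist. Take $H$ and $\chi$ from Lemma~\ref{group}. Let $M_H\to M$ be the cover with group $\rho^{-1}(H)$, whose fiber we identify with $G/H$. Then $\chi\circ\rho$ defines a class $\xi\in H^1(M_H;\Z)$.

{\sc Step 1.} \emph{A compact divisor in a partial compactification of $M_H$.}

Let $\hat M$ be the space of pairs $(x,\sigma)$, where $x\in\ol M$ and $\sigma$ is the germ at $x$ of a section of $M_H\to M$ over $B\cap M$, for some neighborhood $B$ of $x$. Give it the usual topology on germs. If $B$ is a standard polydisc, two sections over $B\cap M$ that agree at one point are equal. Hence $\hat M$ is a Hausdorff complex manifold, and the projection $\varpi:\hat M\to\ol M$ is a local biholomorphism with $\varpi^{-1}(M)=M_H$.

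For each irreducible component $Z$ of $\varpi^{-1}(D)$, let $m_Z$ be the value of $\xi$ on its meridian. Put $\hat E=\sum m_ZZ$. This divisor is nonzero because $\chi(\phi)\ne0$. The exact sequence
\[
H^1(M_H;\Z)\to H^2(\hat M,M_H;\Z)\to H^2(\hat M;\Z)
\]
shows that $c_1(\hat E)=0$.

We claim that the support $K$ of $\hat E$ is compact. Let $B$ be a standard polydisc, and let $(x,\sigma)\in K$ with $x\in B$. After choosing a base point near $x$, the germ $\sigma$ corresponds to a coset $bH$. For one of the finitely many meridians $\gamma$ of $B\cap M$ we have
\[
b^{-1}\rho(\gamma)b\in H,\qquad \chi(b^{-1}\rho(\gamma)b)\ne0 .
\]
Since $\pi_1(B\cap M)$ is abelian, Lemma~\ref{group}(a) shows that this whole group fixes $bH$. So $\sigma$ extends to a section over $B\cap M$. By Lemma~\ref{group}(b), only finitely many sections arise in this way. Thus the closed set $K\cap\varpi^{-1}(B)$ lies in finitely many sheets, each mapped homeomorphically onto $B$. This proves the claim.

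{\sc Step 2.} \emph{Embedding in a finite cover.}

We use separability in the manner of Scott \cite{Scott}. For a finite index subgroup $G_1\subset G$ containing $H$, let $M_1$ be the corresponding cover of $M$, and let $X_1$ be the normalization of $\ol M$ in $M_1$. A section of $M_1\to M$ over $B\cap M$ extends to an open embedding $B\to X_1$. So $M_H\to M_1$ extends to a local biholomorphism $\hat M\to X_1$.

The set of pairs of distinct points of $K$ with the same image in $\ol M$ is compact, because $\varpi$ is locally injective. Each such pair corresponds to two distinct cosets of $H$. By Lemma~\ref{group}(c), it has distinct images in $X_1$ for a suitable $G_1$, and then so do all nearby pairs. Intersecting finitely many subgroups, we find one $G_1$ for which $\hat M\to X_1$ is injective on $K$, and hence on a neighborhood of $K$.

Take a component of this neighborhood that meets $K$. Its image is a smooth connected open set $U\subset X_1$, and $\rho(\pi_1(U\cap M_1))$ is conjugate into $H$. Moreover $U$ contains the compact support of a nonzero divisor $E$, disjoint from $M_1$, with $c_1(E)|_U=0$.

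{\sc Step 3.} \emph{Three disjoint divisors.}

By Lemma~\ref{group}(c) and (d), there is a finite index normal subgroup $G_2$ of $G_1$ with $[G_1:G_2H]\ge3$. Let $M_2$ be the corresponding cover, and $\nu:\ol M_2\to X_1$ a good compactification of $M_2$ over $X_1$. Write $\nu^*E=E^+-E^-$ with $E^\pm$ effective and without common components. Principalizing the ideal $\OO(-E^+)+\OO(-E^-)$ modifies only the boundary. After doing so, we may assume that the positive and negative parts of $\nu^*E$ are disjoint.

The set $\nu^{-1}(U)$ has at least three components, each mapping onto $U$. In each of three of them, choose a connected component of the support of $\nu^*E$. Let $E_1,E_2,E_3$ be the corresponding parts of $\nu^*E$, with signs chosen to make them effective. They are nonzero, connected and pairwise disjoint, and $c_1(E_i)$ vanishes on a neighborhood of the support of $E_i$.

{\sc Step 4.} \emph{Moving $E_3$.}

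Let $\kappa$ be a K\"ahler form on $\ol M_2$, and put $Q(\alpha,\beta)=\int\alpha\wedge\beta\wedge\kappa^{n-2}$ for real $(1,1)$-classes. Then $Q(E_i,E_j)=0$ for all $i,j$. By the Hodge index theorem $Q$ is Lorentzian, so $c_1(E_1)=c\,c_1(E_2)$ for some $c>0$. The $\partial\bar\partial$-lemma gives a pluriharmonic function $\psi$ on $\ol M_2\setminus(E_1\cup E_2)$ with logarithmic singularities along $E_1-cE_2$. It is not constant on any open set.

By the maximum principle $\psi$ is constant on $E_3$, and we normalize the constant to be $0$. At each point of $E_3$ there is a unique holomorphic germ with real part $\psi$ that vanishes on $E_3$. These germs glue to a holomorphic function $w$ on a neighborhood $V\subset\nu^{-1}(U)$ of $E_3$.

Write $\operatorname{div}w=E'+E''$, where $E'$ is supported on $E_3$ and $E''\ge0$ has no component in $E_3$. Since $c_1(E_3)$ vanishes near $E'$, we have $Q(E_3,E')=0$. As $\operatorname{div}w$ is principal on $V$, it follows that
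\[
\int_{E_3}c_1(E'')\wedge\kappa^{n-2}=0 .
\]
The restriction of $E''$ to each component of $E_3$ is effective, so $E''$ does not meet $E_3$.

Choose a neighborhood $V'$ of $E_3$ with compact closure in $V\setminus E''$. Then $|w|$ has a positive lower bound on $\partial V'$. For all small $t\ne0$, the sets $V'\cap w^{-1}(t)$ are therefore nonempty, pairwise disjoint, compact hypersurfaces. Choose an irreducible component $Z_t$ of each, and discard the finitely many that lie in the boundary.

Apply Lemma~\ref{fibration} to $M_2$. The resulting normal subgroup $\Lambda$ of $G_2$ is conjugate into $H$, because $Z_t\subset\nu^{-1}(U)$. It is trivial by Lemma~\ref{group}(d). So the restriction of $\rho$ to $\pi_1(M_2)$ factors through a curve, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{exist}}\label{s:exist}

In this section $M$, $\rho$ and $\tilde M$ are as in Theorem~\ref{exist}, and $G$ is the image of $\rho$. We give $M$ the metric $\omega\ge\omega_0$ of Section~\ref{s:prelim}.

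\begin{lemma}\label{energy}
If the image of each meridian has a positive power that is a multitwist, then there is a $\rho$-equivariant map $\tilde M\to\T$ of finite energy.
\end{lemma}

\begin{proof}
Cover $\ol M$ by finitely many standard polydiscs $B_\alpha$, with a subordinate smooth partition of unity $\theta_\alpha$. The image of each meridian has a finite orbit in $\ol\T$, hence a fixed point. Finitely many commuting isometries of an NPC space that each have a fixed point have a common one, as one sees by projecting successively to their fixed sets. So the flat $\ol\T$-bundle has a flat section $s_\alpha$ over $B_\alpha\cap M$.

The function $d(s_\alpha,s_\beta)$ is locally constant on $B_\alpha\cap B_\beta\cap M$. Since $D$ does not locally separate $\ol M$, it extends to a locally constant function on $B_\alpha\cap B_\beta$. It is therefore bounded on $\operatorname{supp}\theta_\alpha\cap\operatorname{supp}\theta_\beta$.

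Let $s(x)$ be the barycenter of $\sum_\alpha\theta_\alpha(x)\delta_{s_\alpha(x)}$. The barycenter is $1$-Lipschitz for the $L^1$-Wasserstein distance \cite[Theorem 6.3]{Sturm}. So the local Lipschitz constant of $s$ with respect to $\omega_0$, and hence with respect to $\omega$, is bounded on $M$.

It remains to push $s$ into $\T$. Since $\T$ is contractible, the flat $\T$-bundle has a smooth section $v$. For a smooth function $\eta:M\to(0,1)$, the geodesic interpolation $s'=(1-\eta)s+\eta v$ takes values in $\T$. Convexity of $d$ gives, for the local Lipschitz constants,
\[
\operatorname{Lip}s'\le\operatorname{Lip}s+\eta\operatorname{Lip}v+|d\eta|\,d(s,v).
\]
Take $\eta=\sum\epsilon_j\zeta_j$, where $\zeta_j$ is a locally finite partition of unity on $M$ with compact supports. If the constants $\epsilon_j>0$ are small enough, the last two terms are bounded. As $M$ has finite volume, $s'$ has finite energy.
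\end{proof}

\begin{lemma}\label{rank}
If there is a $\rho$-equivariant pluriharmonic map $u:\tilde M\to\T$ of finite energy whose real rank is everywhere at most $2$, then $\rho$ virtually factors through a curve.
\end{lemma}

\begin{proof}
We may assume that $n\ge2$ and, passing to a finite cover, that $G\subset\Mod_3$. Then $G$ acts freely on $\T$, and $u$ descends to a real analytic map $f:M\to\T/G$ inducing $\rho$. It is not constant.

Suppose that the maximal rank is $1$. Near a point of rank $1$, write $u=c\circ\psi$ with $c$ a unit speed curve. The normal component of the harmonic map equation is $|d\psi|^2\nabla_{c'}c'=0$, so $c$ is a geodesic. Its maximal extension is a closed real analytic submanifold of $\T$, and by analyticity it contains $u(\tilde M)$. Then $G$ acts freely and isometrically on the interval $u(\tilde M)$, so $G$ is abelian. This is impossible. Hence the open set $M^\circ$ on which $f$ has rank $2$ is nonempty.

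In holomorphic coordinates put $u_i=du(\partial/\partial z_i)$. Pluriharmonicity says that $\nabla_{\partial/\partial\bar z_j}u_i=0$ for all $i,j$. Differentiating again gives $R(\bar u_i,\bar u_j)u_j=0$, where $R$ is the complexified curvature tensor. At a point of rank $2$, let $e_1,e_2$ be an orthonormal basis of the image of $du$, and write $u_i\wedge u_j=c_{ij}\,e_1\wedge e_2$. With the metric extended complex bilinearly,
\[
0=\langle R(\bar u_i,\bar u_j)u_j,u_i\rangle=|c_{ij}|^2\langle R(e_1,e_2)e_2,e_1\rangle .
\]
The sectional curvature is negative, so all $c_{ij}$ vanish. Thus $du$ has complex rank $1$ on $(1,0)$-vectors, and $\ker du$ is a complex hyperplane. The fibers of $f|_{M^\circ}$ are therefore smooth complex hypersurfaces.

The set $f(M^\circ)$ is a nonempty countable union of embedded real surfaces. The set $f(M\setminus M^\circ)$ has Hausdorff measure $\mathcal H^2$ equal to zero \cite[3.4.3]{Federer}. By the coarea formula \cite[3.2.22]{Federer},
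\[
\int_{f(M^\circ)}\operatorname{vol}_\omega\bigl(f^{-1}(y)\cap M^\circ\bigr)\,d\mathcal H^2(y)\le\int_M|df|^2<\infty .
\]
So for uncountably many $y$, the fiber $f^{-1}(y)$ is a nonempty closed complex hypersurface of $M$ with finite $\omega$-volume, and hence finite $\omega_0$-volume. Choose a connected component of each such fiber. Bishop's theorem \cite{Bishop} says that a pure dimensional closed analytic subset of $\ol M\setminus D$ of finite volume has analytic closure. The closures of our components are thus prime divisors $Z_y$ of $\ol M$, pairwise disjoint in $M$. As $f$ is constant on $Z_y\cap M$, the group $\rho(\pi_1(Z_y\cap M))$ is trivial. Lemma~\ref{fibration} now applies.
\end{proof}

The next lemma is a form of the familiar rigidity of holomorphic families of curves (cf.\ \cite{IS}).

\begin{lemma}\label{unique}
Any two $\rho$-equivariant $\pm$holomorphic maps $u_0,u_1:\tilde M\to\T$ are equal.
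\end{lemma}

\begin{proof}
The function $\delta=d(u_0,u_1)$ descends to $M$. It is plurisubharmonic, because $d$ is convex and both maps are pluriharmonic. By the Ahlfors-Schwarz lemma, $\delta$ is Lipschitz for the product Poincar\'e metric on each $(\D^*)^s\times\D^{n-s}$. So near $D$ it grows at most like $\sum_{j\le s}\log\log(1/|z_j|)$. Applying the maximum principle to $\delta+\epsilon\sum_{j\le s}\log|z_j|$ on a smaller polydisc and letting $\epsilon\to0$, we see that $\delta$ is bounded. It therefore extends to a plurisubharmonic function on $\ol M$, and is constant.

Suppose that the constant is positive. By negative curvature, the Hessian of $d$ at a pair of distinct points is nonnegative, and vanishes only on pairs of vectors tangent to the geodesic joining them. The Levi form of $\delta$ is zero. So for every tangent vector $v$, both $du_0(v)$ and $du_0(Jv)=\pm J\,du_0(v)$ are tangent to this geodesic. Hence $du_0=0$ and $G$ fixes a point of $\T$, which is impossible.
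\end{proof}

\begin{proof}[Proof of Theorem~\ref{exist}]
Uniqueness is Lemma~\ref{unique}. Suppose that $\rho$ does not virtually factor through a curve. By Proposition~\ref{infty} and Lemma~\ref{energy}, Theorem~\ref{DM} applies and gives a pluriharmonic map of finite energy. By Lemma~\ref{rank} its rank is at least $3$ somewhere, so it is $\pm$holomorphic.
\end{proof}

\section{Holomorphic maps into moduli space}\label{s:acyclic}

\subsection{Compactification and the Hodge bundle}
Let $\mathcal A$ be the moduli space of principally polarized abelian varieties of dimension $h$ with level $3$ structure, and let $\mathcal A^*$ be its Satake compactification. We recall three facts.
\begin{itemize}
\item[(F1)] $\mathcal M_h[3]$ has a normal projective compactification $\ol{\mathcal M}_h[3]$ over which the universal curve extends to a stable curve \cite[2.24]{dJ}. The direct image of its relative dualizing sheaf is the \emph{Hodge bundle} $\E$, of rank $h$. Put $\lambda=\det\E$.
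\item[(F2)] The Torelli map $\mathcal M_h[3]\to\mathcal A$ has finite fibers. It extends to a morphism $\ol{\mathcal M}_h[3]\to\mathcal A^*$ that pulls a very ample line bundle $\OO(1)$ back to a positive power of $\lambda$ \cite[V.2]{FC}.
\item[(F3)] Every holomorphic map $(\D^*)^s\times\D^{n-s}\to\mathcal A$ extends to a holomorphic map $\D^n\to\mathcal A^*$ \cite{Borel}.
\end{itemize}

\begin{lemma}\label{extend}
Let $M$ and $N$ be as in Theorem~\ref{acyclic}. Every holomorphic map $f:M\to N$ extends to a meromorphic map from $\ol M$ to any projective compactification of $N$.
\end{lemma}

\begin{proof}
By Zariski's main theorem, $N$ is dense and open in a projective variety $N^*$ that is finite over $\mathcal A^*$. By (F3), the composite $M\to\mathcal A$ extends to $\ol M\to\mathcal A^*$. The compact analytic space $W=\ol M\times_{\mathcal A^*}N^*$ is finite over $\ol M$. The graph of $f$ is a closed irreducible analytic subset of $W|_M$ of maximal dimension, so it is an irreducible component. Its closure is then an irreducible component of $W$. Thus $f$ is meromorphic as a map to $N^*$, and all projective compactifications of $N$ are birational.
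\end{proof}

For the rest of this section and the next, $f$ satisfies the hypotheses of Theorem~\ref{acyclic}. Choose a projective good compactification $\ol N$ that maps to $\ol{\mathcal M}_h[3]$. It carries a stable curve, the bundles $\E$ and $\lambda$, and a morphism $\sigma:\ol N\to\mathcal A^*$. By Lemma~\ref{extend} we can choose $\ol M$ so that $f$ extends to a holomorphic map $\bar f:\ol M\to\ol N$.

Call a bundle on $\ol N$ \emph{tautological} if it is a direct sum of bundles $\E^{\otimes i}\otimes(\E^*)^{\otimes j}$. We work in the derived category of bounded complexes of analytic sheaves with coherent cohomology.

\begin{lemma}\label{serre}
Suppose that a complex $K$ on $\ol N$ satisfies $R\Gamma(K\otimes\E^{\otimes l})=0$ for all $l\ge0$. Then $R\Gamma(K\otimes W)=0$ for every tautological $W$, and $K|_N=0$.
\end{lemma}

\begin{proof}
Both $\lambda=\bigwedge^h\E$ and $\E^*\otimes\lambda=\bigwedge^{h-1}\E$ are direct summands of tensor powers of $\E$. So for large $m$, the bundle $W\otimes\lambda^m$ is a direct summand of a sum of tensor powers of $\E$. By (F2) and the projection formula, the complex $L=R\sigma_*(K\otimes W)$ satisfies $R\Gamma(L(m))=0$ for large $m$.

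For large $m$, Serre's theorems show that the cohomology sheaves $\mathcal H^j(L)(m)$ are globally generated and have no higher cohomology. The second property gives $H^0(\mathcal H^j(L)(m))=H^j(R\Gamma(L(m)))=0$, and the first then gives $L=0$. In particular $R\Gamma(K\otimes W)=0$.

Taking $W=\OO$, we have $R\sigma_*K=0$. Let $\ol N\to N'\to\mathcal A^*$ be the Stein factorization of $\sigma$. Direct image under a finite map is exact and kills no nonzero sheaf, so the derived direct image of $K$ on $N'$ vanishes. By (F2), each point of $N$ is isolated in its $\sigma$-fiber. Hence $\ol N\to N'$ is an isomorphism over a neighborhood of the image of that point, and $K|_N=0$.
\end{proof}

\subsection{The key lemma and the proof of Theorem~\ref{acyclic}}
Write $\Omega^a(\log)$ for the sheaf of $a$-forms with logarithmic poles along the whole boundary. Since $\bar f^{-1}(\ol N\setminus N)\subset D$, pullback of forms defines
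\[
K_a=\operatorname{Cone}\bigl(\Omega^a_{\ol N}(\log)\to R\bar f_*\Omega^a_{\ol M}(\log)\bigr).
\]
Its cohomology is coherent by Grauert's theorem.

\begin{lemma}[{\bf Key Lemma}]\label{key}
For all $a,l\ge0$ we have $R\Gamma(K_a\otimes\E^{\otimes l})=0$.
\end{lemma}

We prove this in Section~\ref{s:key}.

\begin{proof}[Proof of Theorem~\ref{acyclic}]
By Lemmas~\ref{key} and \ref{serre}, $K_a|_N=0$ for every $a$. Put $M'=\bar f^{-1}(N)$, and let $j:M\to M'$ be the inclusion. Filtering the de Rham complexes by degree, we find that
\[
\Omega^\bullet_N\to R\bar f_*\Omega^\bullet_{M'}(\log)
\]
is a quasi-isomorphism. The source resolves $\C_N$, and $\Omega^\bullet_{M'}(\log)$ represents $Rj_*\C_M$ \cite[3.1.8]{Deligne}. So $\C_N\to Rf_*\C_M$ is an isomorphism, and the same holds over $\Q$.

The complex $Rf_!\Q_M=R\bar f_*j_!\Q_M$ is constructible, because $\bar f:M'\to N$ is proper. Its Verdier dual is $Rf_*\Q_M[2\dim M]=\Q_N[2\dim M]$. Biduality gives $Rf_!\Q_M\cong\Q_N[-2r]$. Taking stalks, we obtain for every fiber $F$
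\[
H_c^{2r}(F;\Q)=\Q,\qquad H^i_c(F;\Q)=0\quad(i\ne2r).
\]
In particular $F\ne\emptyset$. If $e=\dim F$, then $H_c^{2e}(F;\Q)$ has a basis indexed by the $e$-dimensional irreducible components of $F$. So $e=r$ and there is just one such component. Every component of a fiber of $f$ has dimension at least $\dim M-\dim N=r$, so $F$ is irreducible.
\end{proof}

\section{Proof of the Key Lemma}\label{s:key}

We use the following theorem of Deligne \cite[3.2]{Deligne}; see \cite{Fujiki} for the K\"ahler setting. If $\ol X$ is a good compactification of $X$, then $H^*(X;\Q)$ carries a mixed Hodge structure with
\begin{equation}\label{deligne}
\operatorname{Gr}^a_FH^{a+i}(X;\C)=H^i\bigl(\ol X,\Omega^a_{\ol X}(\log)\bigr).
\end{equation}
This is functorial for holomorphic maps that extend to the compactifications. A bijective morphism of mixed Hodge structures is bijective on each $\operatorname{Gr}^a_F$.

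\subsection{Fiber powers}
Fix $l\ge0$. Let $\pi:\ol P\to\ol N$ be the $l$-fold fiber power of the stable curve, and let $\pi':\ol P'\to\ol M$ be its pullback by $\bar f$. Let $P$ and $P'$ be the parts over $N$ and $M$, and let $\Phi:\ol P'\to\ol P$ be the natural map. Put
\[
\Omega^1_\pi=\bigoplus_{i=1}^l\mathrm{pr}_i^*\omega_{\rm rel},\qquad \Omega^b_\pi=\textstyle\bigwedge^b\Omega^1_\pi,
\]
where $\omega_{\rm rel}$ is the relative dualizing sheaf of the curve.

We describe $\ol P'$ locally; the description of $\ol P$ is the same. Let $D=\{t_1\cdots t_s=0\}$ in a standard polydisc. Near a node, the stable curve has an equation $xy=v$, where $v$ is a function on the base that vanishes only on $D$. After absorbing a unit into $x$, we may take $v$ to be a monomial in the $t_j$. So $\ol P'$ is locally the product of a manifold and a variety
\[
\{x_iy_i=t^{\alpha_i},\ i=1,\dots,e\}\subset\C^s\times\C^{2e}.
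\]
This variety is a complete intersection that is smooth in codimension one. It is therefore a normal toric variety, with torus $\{t_1\cdots t_s\ne0\}$.

The sheaf $\Omega^1_{\ol P'}(\log)$ of this toroidal pair is locally free. A basis consists of the $dt_j/t_j$, the $dx_i/x_i$ and the differentials of the remaining coordinates. We write $\Omega^a_{\ol P'}(\log)$ for its exterior powers. Since $dx/x$ generates $\omega_{\rm rel}$ at a node, there are exact sequences of vector bundles, compatible with pullback by $\Phi$:
\begin{equation}\label{seq}
\begin{gathered}
0\to\pi^*\Omega^1_{\ol N}(\log)\to\Omega^1_{\ol P}(\log)\to\Omega^1_\pi\to0,\\
0\to\pi'^*\Omega^1_{\ol M}(\log)\to\Omega^1_{\ol P'}(\log)\to\Phi^*\Omega^1_\pi\to0 .
\end{gathered}
\end{equation}

\begin{lemma}\label{powers}
For every $a$, the pullback
\[
\Phi^*:H^*\bigl(\ol P,\Omega^a_{\ol P}(\log)\bigr)\to H^*\bigl(\ol P',\Omega^a_{\ol P'}(\log)\bigr)
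\]
is bijective.
\end{lemma}

\begin{proof}
The map $P\to N$ is a fiber bundle with compact fiber, and $P'\to M$ is its pullback. By the hypothesis on $f$ and the Leray spectral sequence, $H^*(P;\Q)\to H^*(P';\Q)$ is bijective.

Let $\beta:X'\to\ol P'$ be the canonical resolution of $\ol P'$, followed by the canonical resolution of the boundary \cite{BM}. Then $X'$ is projective over $\ol M$, so it is a good compactification of $P'$. The construction commutes with local analytic isomorphisms. On each local model its centers are therefore invariant under the torus and under translations of the smooth factor, so $\beta$ is locally a toric modification. Consequently
\[
\beta^*\Omega^a_{\ol P'}(\log)=\Omega^a_{X'}(\log),\qquad R\beta_*\OO_{X'}=\OO_{\ol P'} .
\]
Hence the logarithmic forms on $\ol P'$ and on $X'$ have the same cohomology. The same applies to the corresponding resolution $X\to\ol P$.

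Finally, take a good compactification $X''$ of $P'$ that maps holomorphically to both $X'$ and $X$. Both maps induce bijective morphisms of mixed Hodge structures on the open parts. By \eqref{deligne}, both induce bijections on the cohomology of logarithmic forms. The lemma follows.
\end{proof}

\subsection{The induction}
For a stable curve, the zeroth and first direct images of $\OO$ are $\OO$ and $\E^*$, and those of $\omega_{\rm rel}$ are $\E$ and $\OO$. By the K\"unneth formula, every $R^j\pi_*\Omega^b_\pi$ is tautological, and
\begin{equation}\label{top}
R^j\pi_*\Omega^l_\pi\cong\bigl(\E^{\otimes(l-j)}\bigr)^{\oplus\binom lj}\qquad(0\le j\le l).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{key}]
We argue by descending induction on $a$ and, for fixed $a$, by ascending induction on $l$. For large $a$ we have $K_a=0$. Assume that the assertion holds for all $(a',l')$ with $a'>a$, and for all $(a,l')$ with $l'<l$.

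Take the $l$-fold fiber power. Since $\Omega^1_\pi$ has rank $l$, the first sequence in \eqref{seq} gives a filtration of $\Omega^{a+l}_{\ol P}(\log)$ with graded pieces
\[
\pi^*\Omega^{c}_{\ol N}(\log)\otimes\Omega^{a+l-c}_\pi,\qquad a\le c\le a+l .
\]
The piece with $c=a$ is a quotient of the whole sheaf. The second sequence gives the analogous filtration on $\ol P'$, and $\Phi^*$ respects the two filtrations.

Put $L_c=R\pi_*\Omega_\pi^{a+l-c}$. The map $\pi$ is flat and proper. By base change and the projection formula, the map that $\Phi^*$ induces on the cohomology of the $c$-th pieces is
\[
R\Gamma\bigl(\Omega^c_{\ol N}(\log)\otimes L_c\bigr)\to R\Gamma\bigl(R\bar f_*\Omega^c_{\ol M}(\log)\otimes^{L}L_c\bigr).
\]
Its cone is $R\Gamma(K_c\otimes^LL_c)$.

For $c>a$ this cone vanishes, by the inductive hypothesis and Lemma~\ref{serre}, because the cohomology sheaves of $L_c$ are tautological. By Lemma~\ref{powers}, $\Phi^*$ is bijective on the cohomology of the whole sheaf. The five lemma shows that it is bijective on the remaining piece too, so
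\[
R\Gamma\bigl(K_a\otimes^LR\pi_*\Omega^l_\pi\bigr)=0 .
\]
For $j>0$ we have $R\Gamma(K_a\otimes R^j\pi_*\Omega^l_\pi)=0$, by \eqref{top} and the induction on $l$. It follows that the same holds for $j=0$. By \eqref{top}, this says that $R\Gamma(K_a\otimes\E^{\otimes l})=0$.
\end{proof}

\section{Proof of Theorem~\ref{main} and Corollary~\ref{cor}}\label{s:main}

\begin{lemma}\label{level}
There are $h\ge2$ and a torsion-free finite index subgroup $\Gamma_0\subset\Mod$ with the following property. For every finite index subgroup $\Gamma'\subset\Gamma_0$, the smooth quasiprojective variety $\T/\Gamma'$ has a morphism with finite fibers to $\mathcal M_h[3]$.
\end{lemma}

\begin{proof}
Fill in the punctures of $S$ as cone points of order $7$. The resulting closed orbifold is hyperbolic, so it has a finite regular cover by a closed surface $S_h$ of genus $h\ge2$. Lifting complex structures gives an injective holomorphic map $\T\to\T(S_h)$.

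The mapping classes of $S$ that lift form a finite index subgroup. Their lifts form a subgroup of the mapping class group of $S_h$, which is an extension of the former by the finite deck group \cite{BH}. The lifts that act trivially on $H_1(S_h;\Z/3)$ form a torsion-free group, so they map isomorphically onto a finite index subgroup $\Gamma_0\subset\Mod$.

For $\Gamma'\subset\Gamma_0$ of finite index we obtain a locally injective holomorphic map $\T/\Gamma'\to\mathcal M_h[3]$. It is algebraic by Lemma~\ref{extend} and Chow's theorem, so its fibers are finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose a finite index normal subgroup $\Gamma'$ of $\Gamma$ contained both in $\Gamma_0$ and in the subgroup of hypothesis (ii). Put $M=\tilde M/\Gamma'$ and $N=\T/\Gamma'$. Then $M$ is quasi-K\"ahler, and the cover $\tilde M$ defines a surjection $\rho:\pi_1(M)\to\Gamma'$, which is sufficiently large.

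Since $N$ is aspherical, $\rho$ is induced by a continuous map $f:M\to N$, unique up to homotopy. By (i), its lift $\tilde M\to\T$ induces a quasi-isomorphism of rational chain complexes. These are complexes of free $\Q\Gamma'$-modules, so it is a chain homotopy equivalence over $\Q\Gamma'$. Therefore
\begin{equation}\label{equiv}
\text{$f$ is bijective on homology and cohomology with coefficients in any $\Q\Gamma'$-module.}
\end{equation}

We claim that $\rho$ does not virtually factor through a curve. Since $k\ge2$, powers of the twists about two disjoint curves generate a subgroup $A\cong\Z^2$ of infinite index in $\Gamma'$. For $L=\Q[\Gamma'/A]$ we have $H_2(N;L)=H_2(A;\Q)=\Q$. For any finite cover $M_1\to M$, the map $H_2(M_1;L)\to H_2(N;L)$ is onto, by transfer and \eqref{equiv}.

Suppose that $\rho|_{\pi_1(M_1)}$ factors through a curve $C$. Then $M_1\to N$ factors through $C$ up to homotopy, so $H_2(C;L)\ne0$. On the other hand, the image of $\pi_1(C)$ has finite index in $\Gamma'$, so all its orbits on $\Gamma'/A$ are infinite. Thus $H_2(C;L)$ is a direct sum of second homology groups of connected noncompact surfaces, and it vanishes. This proves the claim.

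Theorem~\ref{exist} now gives a unique $\Gamma'$-equivariant $\pm$holomorphic map $u:\tilde M\to\T$. For $\gamma\in\Gamma$, the map $\gamma^{-1}\circ u\circ\gamma$ has the same properties, because $\Gamma'$ is normal. So it equals $u$, and $u$ is $\Gamma$-equivariant.

Conjugating the complex structure of $\tilde M$ if necessary, we may assume that $u$ is holomorphic, and we take $f$ to be the map it induces. By \eqref{equiv} and Lemma~\ref{level}, Theorem~\ref{acyclic} applies to $f$. Since $\tilde M=M\times_N\T$, the fibers of $u$ are those of $f$. They are therefore nonempty and have the stated properties. If $r=0$, each fiber is a single point. Then $u$ is a bijective holomorphic map of complex manifolds, hence a biholomorphism.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(a) The homotopy equivalence identifies $\pi_1(M)$ with $\Gamma$, and the universal cover of $M$ is contractible. Theorem~\ref{main} gives a $\pm$biholomorphism $M\to\T/\Gamma$ inducing the same identification. Since $\T/\Gamma$ is aspherical, the two maps are homotopic.

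(b) With the notation of the preceding proof, a fiber $F$ of $u$ is isomorphic to a fiber of $f$. By Lemma~\ref{extend}, it is Zariski open in an irreducible compact analytic space. A bounded holomorphic function on $F$ extends to a resolution of that space, so it is constant. If such functions separate the points of $\tilde M$, then $F$ is a point and $r=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} E. Bierstone and P. Milman, \emph{Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant}, Invent. Math. 128 (1997).

\bibitem{BH} J. Birman and H. Hilden, \emph{On isotopies of homeomorphisms of Riemann surfaces}, Ann. of Math. 97 (1973).

\bibitem{Bishop} E. Bishop, \emph{Conditions for the analyticity of certain sets}, Michigan Math. J. 11 (1964).

\bibitem{BK} J. Fern\'andez de Bobadilla and J. Koll\'ar, \emph{Homotopically trivial deformations}, J. Singul. 5 (2012).

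\bibitem{Borel} A. Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. 6 (1972).

\bibitem{CT} J. Carlson and D. Toledo, \emph{Harmonic mappings of K\"ahler manifolds to locally symmetric spaces}, Publ. Math. IH\'ES 69 (1989).

\bibitem{CLPT} B. Claudon, F. Loray, J. V. Pereira and F. Touzet, \emph{Holonomy representation of quasi-projective leaves of codimension one foliations}, arXiv:1704.00484.

\bibitem{CS} K. Corlette and C. Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. 144 (2008).

\bibitem{CG} M. Cornalba and P. Griffiths, \emph{Analytic cycles and vector bundles on non-compact algebraic varieties}, Invent. Math. 28 (1975).

\bibitem{DM1} G. Daskalopoulos and C. Mese, \emph{Rigidity of Teichm\"uller space}, Invent. Math. 224 (2021), 791--916. We refer to the text and numbering of arXiv:1502.03367.

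\bibitem{DM2} G. Daskalopoulos and C. Mese, \emph{Infinite energy maps and rigidity}, arXiv:2112.13961.

\bibitem{DW} G. Daskalopoulos and R. Wentworth, \emph{Classification of Weil-Petersson isometries}, Amer. J. Math. 125 (2003).

\bibitem{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem{Deligne} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem{Federer} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{Fujiki} A. Fujiki, \emph{Duality of mixed Hodge structures of algebraic varieties}, Publ. RIMS 16 (1980).

\bibitem{Ghys} \'E. Ghys, \emph{\`A propos d'un th\'eor\`eme de J.-P. Jouanolou concernant les feuilles ferm\'ees des feuilletages holomorphes}, Rend. Circ. Mat. Palermo 49 (2000).

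\bibitem{Grossman} E. Grossman, \emph{On the residual finiteness of certain mapping class groups}, J. London Math. Soc. 9 (1974).

\bibitem{Harer} J. Harer, \emph{The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. 84 (1986).

\bibitem{IS} Y. Imayoshi and H. Shiga, \emph{A finiteness theorem for holomorphic families of Riemann surfaces}, in Holomorphic functions and moduli II, Springer, 1988.

\bibitem{Ivanov} N. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Amer. Math. Soc., 1992.

\bibitem{JW} L. Ji and S. Wolpert, \emph{A cofinite universal space for proper actions for mapping class groups}, Contemp. Math. 510 (2010).

\bibitem{JY} J. Jost and S.-T. Yau, \emph{On the rigidity of certain discrete groups and algebraic varieties}, Math. Ann. 278 (1987).

\bibitem{KP} J. Koll\'ar and J. Pardon, \emph{Algebraic varieties with semialgebraic universal cover}, J. Topol. 5 (2012).

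\bibitem{LMW} Y. Liu, L. Maxim and B. Wang, \emph{Aspherical manifolds, Mellin transformation and a question of Bobadilla-Koll\'ar}, J. Reine Angew. Math. 781 (2021).

\bibitem{MP} J. McCarthy and A. Papadopoulos, \emph{Dynamics on Thurston's sphere of projective measured foliations}, Comment. Math. Helv. 64 (1989).

\bibitem{Pereira} J. V. Pereira, \emph{Fibrations, divisors and transcendental leaves}, J. Algebraic Geom. 15 (2006).

\bibitem{Sampson} J. H. Sampson, \emph{Some properties and applications of harmonic mappings}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem{Scott} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978).

\bibitem{Siu} Y.-T. Siu, \emph{The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. 112 (1980).

\bibitem{Sturm} K.-T. Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003).

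\bibitem{Sun} Y. Sun, \emph{Regularity of harmonic maps into Teichm\"uller space}, arXiv:2509.05506.

\bibitem{Totaro} B. Totaro, \emph{The topology of smooth divisors and the arithmetic of abelian varieties}, Michigan Math. J. 48 (2000).

\bibitem{W1} S. Wolpert, \emph{Chern forms and the Riemann tensor for the moduli space of curves}, Invent. Math. 85 (1986).

\bibitem{W2} S. Wolpert, \emph{Geometry of the Weil-Petersson completion of Teichm\"uller space}, Surv. Differ. Geom. 8 (2003).

\bibitem{Yamada} S. Yamada, \emph{On the geometry of Weil-Petersson completion of Teichm\"uller spaces}, Math. Res. Lett. 11 (2004).

\end{thebibliography}
\end{document}
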